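\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Volume growth and asymptotic cones of shrinking GRS]
{On the volume growth and the asymptotic cones of shrinking gradient Ricci solitons with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that each end of a complete shrinking gradient Ricci soliton with bounded curvature has volume growth of an exact integer order $k$ and, off a set of density zero, is asymptotic to products of $\R^k$ with compact shrinking solitons. We also prove that the soliton has a unique tangent cone at infinity, which is a metric cone.
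\end{abstract}

\maketitle

\section{Introduction}

The volume of a complete noncompact shrinking gradient Ricci soliton (GRS) grows at most like that of Euclidean space, by Cao and Zhou (\cite{CZ}) and Munteanu (\cite{Mu}), and at least linearly, by Munteanu and Wang (\cite{MW1}). When the curvature is bounded, Naber (\cite{Naber}) showed that limits along the integral curves of $\nabla f$ split off a line, and Chow and Lu (\cite{CL}) showed this for limits along arbitrary divergent sequences.

Chow and Lu also conjectured that a noncompact shrinking GRS either splits off a line globally or has quadratic curvature decay. The soliton of Bamler, Cifarelli, Conlon and Deruelle (\cite{BCCD}) does neither. In the K\"ahler case the correct replacement for this dichotomy is known. By Sun and Zhang (\cite{SZ}), the soliton is a Fano fibration over an affine cone. By Li and Zhang (\cite{LZ1}, \cite{LZ2}), the fibration governs the volume growth, and its base is the unique tangent cone at infinity. These results rest on complex geometry. For real shrinking GRS with bounded scalar curvature, Li and Zhang proved uniqueness of the tangent cone in dimension $4$, and in higher dimensions they reduced it to the local compactness of a certain limit space.

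\medskip
In this paper we prove a Riemannian counterpart of the K\"ahler picture, in every dimension, for shrinking GRS with bounded curvature (Theorem \ref{thm main} below). Given an end, let $k$ be the largest number of lines split off by a limit at infinity of that end. We show the following.
\begin{itemize}
\item The volume of the end grows exactly like $\rho^k$. In particular, the order of growth is an integer, and it is never $n-1$.
\item Off a set of density zero, the end is asymptotic to products of $\R^k$ with \emph{compact} shrinking GRS.
\item The blow-downs of the soliton converge to a unique metric cone, in which the end accounts for a subcone of dimension $k$.
\end{itemize}
The proof applies to all noncollapsed Type I solutions. For example, at a Type I singular time $T$ of a closed manifold, the volume is comparable to $(T-t)^{j/2}$ for an integer $j$ (Corollary \ref{cor closed}). We do not settle the other two conjectures in \cite{CL}, that the curvature is always bounded and that the Ricci curvature cannot be everywhere positive.

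The closest earlier work in method is that of Gianniotis (\cite{G1}, \cite{G2}, \cite{G3}), Gianniotis and Leskas (\cite{GL}) and Fang and Li (\cite{FL}) on the singular set of a Ricci flow. The idea that the drop of entropy at $k+1$ independent points controls the Hessian of a splitting map, and so keeps the map from degenerating at most points, is due to Cheeger, Jiang and Naber (\cite{CJN}). It was adapted to Type I solutions in \cite{G2}. Induction on the value of a monotone quantity goes back to Naber and Valtorta (\cite{NV}). Our argument uses splitting maps only where the fibers are compact. There the maps are onto, so that we can average with respect to Lebesgue measure on the target. Where the fibers are noncompact, the theorem of Chow and Lu shows that the points of least entropy form a set of lower dimension, and we show that paths can avoid most of this set.

\medskip
We end this section with the facts about shrinking GRS that we shall need. All manifolds are connected. We normalize a complete shrinking GRS $(\M^n,g,f)$ by
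\begin{equation}\label{eq soliton}
\Rc+\nabla^2f=\tfrac12 g\quad\text{and}\quad R+|\nabla f|^2=f .
\end{equation}
Then $R\geq0$ (\cite{Chen}). If $O$ is a minimum point of $f$, then (\cite{CZ}, \cite{HM})
\begin{equation}\label{eq f growth}
\big|\,d(O,x)-2\sqrt{f(x)}\,\big|\leq5n .
\end{equation}
Let $\psi_a$, $a\in\R$, be the flow of $\nabla f$, and let $\varphi_t\doteqdot\psi_{-\log|t|}$. The Ricci flow $g(t)\doteqdot|t|\varphi_t^*g$, $t<0$, is the \textbf{canonical form} of the soliton. If the curvature is bounded, then this solution is $\kappa$-noncollapsed for some $\kappa>0$ (\cite{Naber}). The splitting theorem of \cite[Corollary 2.1 and Theorem 3.1]{CL} then reads as follows.

\begin{theorem}[Chow and Lu]\label{thm CL}
Let $(\M,g(t))$ be a complete noncompact shrinking GRS in canonical form with bounded curvature, and let $x_i\to\infty$. Then $(\M,g(t),x_i)$ subconverges smoothly to the product of $\R$ with an ancient solution of the Ricci flow.
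\end{theorem}

\section{Limits of Type I solutions}

Fix $n\geq2$ and positive constants $\kappa,A_0,A_1,\ldots$. By a \textbf{Type I solution} we mean a complete Ricci flow $(\M^n,g(t))$, $t\in(-T,0)$, with $0<T\leq\infty$, such that
\begin{equation}\label{eq type I}
|\nabla^j\Rm|\leq A_j|t|^{-1-j/2}\quad(j\geq 0),\qquad \Vol_{g(t)}B_{g(t)}\big(x,\sqrt{|t|}\big)\geq\kappa|t|^{n/2}
\end{equation}
for all $x$ and $t$. By Shi's estimates, the bounds with $j\geq1$ follow from the one with $j=0$ after decreasing $T$. This class is invariant under parabolic rescaling. By Hamilton's theorem (\cite{Ham}), every sequence of pointed Type I solutions with $T_i\to\infty$ subconverges smoothly to an ancient one. Unless we say otherwise, constants in Sections 2, 3 and 6 depend only on $n$, $\kappa$ and the $A_j$.

We write $d_s$, $\diam_s$ and $B_s(x,\rho)$ for the distance, the diameter and the open balls of $g(-s^2)$, and we let $\Box\doteqdot\partial_t-\Delta$. By \eqref{eq type I} and \cite[Lemma 8.3(b)]{Per}, there is a constant $K\geq1$ such that
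\begin{equation}\label{eq distortion}
d_s\leq d_r+K(s-r)\quad\text{and}\quad (r/s)^Kd_s\leq d_r\leq(s/r)^Kd_s\quad\text{for }r\leq s .
\end{equation}
Solutions of the heat equation, and of the Lichnerowicz heat equation $\partial_th=\Delta_Lh$, are always assumed to have polynomial growth, locally uniformly in time. Recall that $\Box u=0$ implies $\partial_t\nabla^2u=\Delta_L\nabla^2u$. The next lemma is standard. Its proof is in Section \ref{sec standard}.

\begin{lemma}\label{lem standard}
After increasing $K$, the following hold on every Type I solution.

\emph{(a)} For each $z\in\M$ there is a solution $H_z=(4\pi|t|)^{-n/2}e^{-f_z}$ of the conjugate heat equation such that $d\nu_z\doteqdot H_z\,d\!\Vol$ has unit mass and
\[
H_z(y,-s^2)\leq Cs^{-n}e^{-d_s(z,y)^2/Cs^2},\qquad H_z(\cdot,-s^2)\geq c(\rho)s^{-n}\ \text{ on }B_s(z,\rho s).
\]
It is the only positive solution of unit mass which satisfies such an upper bound with some constant $C$.

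\emph{(b)} The entropy $\E_z(s)\doteqdot\int f_z\,d\nu_z|_{t=-s^2}-\frac n2$ is nonincreasing in $s$ and satisfies $-C\leq\E_z\leq0$. With $S_z\doteqdot\Rc+\nabla^2f_z-\frac{g}{2|t|}$, we have
\[
\int_{-4s^2}^{-s^2}|t|\int_\M|S_z|^2\,d\nu_z\,dt\leq\E_z(s)-\E_z(4s).
\]

\emph{(c)} If Type I solutions converge smoothly and $z_i\to z$, then $H_{z_i}\to H_z$ smoothly on compact sets, and $\E_{z_i}(s)\to\E_z(s)$.

\emph{(d)} If $\Box u=0$ for $t\geq-s^2$ and $|\nabla u|\leq\Gamma$ at $t=-s^2$, then $|\nabla u|\leq\Gamma$ afterwards. The limit $u_0\doteqdot\lim_{t\to0}u(\cdot,t)$ exists, and $|u_0-u(\cdot,-r^2)|\leq C\Gamma r$ for $r\leq s$.

\emph{(e)} If $\partial_th=\Delta_Lh$ and $|h|\leq(1+d_s(z,\cdot)/s)^p$ at $t=-s^2$, then
\[
|h|(\cdot,-r^2)\leq C_p\,(s/r)^{2K}\big(1+d_s(z,\cdot)/s\big)^p\quad\text{for }r\leq s .
\]
In particular, $h$ is determined by its initial value.
\end{lemma}

A \textbf{model} is an ancient Type I solution of the form $\R^k\times\N$, where $0\leq k\leq n$ and $\N$ is a \emph{compact} shrinking GRS in canonical form or a point. Note that $k\neq n-1$, because a circle is not a shrinking GRS. We write $\xi$ for the coordinate on $\R^k$. With the following lemma, compare \cite[Proposition 4.1]{G2}.

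\begin{lemma}\label{lem spine}
There is a constant $D$ with the following properties.

\emph{(a)} Suppose that $\E_z$ is constant for some point $z$ of an ancient Type I solution. Then the solution is $\R^k\times\N$, where $\N$ is a shrinking GRS in canonical form or a point. The splitting can be chosen so that any two points $(\xi,q)$ and $(\xi',q')$ with constant entropy satisfy $d_s(q,q')\leq Ds$ for all $s>0$.

\emph{(b)} On a model we have $\diam_s\N\leq Ds$ and
\begin{equation}\label{eq model kernel}
f_{(\xi',q')}=\frac{|\xi-\xi'|^2}{4|t|}+f_\N ,
\end{equation}
where $f_\N$ is a potential function of $\N$ which does not depend on $(\xi',q')$. The entropy $\E_z(s)$ depends on neither $z$ nor $s$. The set of pointed models is sequentially compact.
\end{lemma}

\begin{proof}
(a) Lemma \ref{lem standard}(b) gives $S_z\equiv0$. The conjugate heat equation then becomes $\partial_tf_z=|\nabla f_z|^2$, so the solution is the canonical form of a shrinking GRS. A parallel vector field $V$ satisfies $V=2\nabla\langle V,\nabla f\rangle$ by \eqref{eq soliton}. Hence the solution is a product $\R^k\times\N$ in which $\N$ has no nonzero parallel vector fields, and $\nu_z$ is a product measure.

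If $\E_{z'}$ is also constant, then $\nabla^2(f_{z'}-f_z)=0$. So $f_{z'}-f_z$ depends only on $\xi$ and $t$, and $\nu_z$ and $\nu_{z'}$ have the same marginal on $\N$. By Lemma \ref{lem standard}(a), at time $-s^2$ this marginal gives mass greater than $\frac12$ to each of $B_s(q,Cs)$ and $B_s(q',Cs)$. These two balls therefore meet.

(b) At a maximum point of the potential of $\N$, normalized as in \eqref{eq soliton}, we have $f=R\leq C$. So \eqref{eq f growth} bounds the diameter. With $f_\N$ normalized to have unit mass, the right side of \eqref{eq model kernel} defines a solution of the conjugate heat equation with a Gaussian bound centered at $(\xi',q')$. Uniqueness gives \eqref{eq model kernel}, and the entropy is then constant. Finally, a limit of models has the form $\R^k\times\N$ with $\N$ compact, and it has constant entropy by Lemma \ref{lem standard}(c). By (a), it is a model.
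\end{proof}

Fix an integer $L>K+D+2\sqrt n+3$. By the \textbf{ball} $(x,s)$, of radius $s$, we mean the open set
\[
B(x,s)\doteqdot B_s(x,Ls).
\]
We say that $(x,s)$ is \textbf{$(k,\eps)$-fibered} if $T>s^2/\eps$ and there are a model $\R^k\times\N$ and an embedding $\Psi:\{|\xi|\leq\eps^{-1}\}\times\N\to\M$ such that:
\begin{enumerate}
\item $x\in\Psi(\{0\}\times\N)$;
\item for $t\in[-\eps^{-1},-\eps]$, the metric $s^{-2}\Psi^*g(s^2t)$ differs from that of the model by less than $\eps$ in $C^{\lfloor1/\eps\rfloor}$.
\end{enumerate}
We then use $\Psi$ to regard $\xi$ as a function near $x$. For $\mu\in\R$, we say that $(x,s)$ is \textbf{$(\mu,\eps)$-tight} if it is $(k,\eps)$-fibered for some $k$ and $|\E_x(s)-\mu|\leq\eps$.

A sequence of rescaled $(k,\eps_i)$-fibered balls with $\eps_i\to0$ subconverges to a model with the same $k$. Conversely, if a sequence of rescaled balls converges to a model, then its terms are eventually $(k,\eps)$-fibered, for any given $\eps$. When we argue ``by compactness'' we refer to these two facts and to Lemma \ref{lem standard}(c).

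\section{Regions which are fibered by compact shrinking GRS}

In this section we use solutions of the heat equation as coordinates on the base of a fibered region, and we show that they remain nondegenerate at all smaller scales over most of the base. Let $p\doteqdot2K$. We begin with the heat equation on a model.

\begin{lemma}\label{lem model heat}
There is a $\gamma>0$ with the following property. Let $v$ solve the heat equation on a model for $t\geq-s^2$, and suppose that $s|\nabla^2v|\leq(1+d_s(z,\cdot)/s)^p$ at $t=-s^2$. Then
\[
r|\nabla^2v|(\cdot,-r^2)\leq C(\rho)(r/s)^\gamma\quad\text{on }B_s(z,\rho s),\quad\text{for }r\leq s/2 .
\]
Consequently, an ancient solution with bounded gradient is an affine function of $\xi$ which is independent of time.
\end{lemma}

\begin{proof}
We may take $s=1$ and $\xi(z)=0$. Let $\nu_\N$ be the probability measure on $\N$ defined by $f_\N$. Write $v=\bar v+w$, where $\bar v(\xi,t)\doteqdot\int_\N v\,d\nu_\N$. Then $\bar v$ solves the heat equation on $\R^k$. So does its Hessian, and hence $|\nabla^2\bar v|\leq C(\rho)$ for $|\xi|\leq\rho$.

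Suppose that $\N$ is not a point. If $\phi$ is an eigenfunction of the drift Laplacian of $\N$ at $t=-1$, with eigenvalue $\lambda>0$, then the Bochner formula gives
\[
\int|\nabla^2\phi|^2d\nu_\N=\big(\lambda-\tfrac12\big)\int|\nabla\phi|^2d\nu_\N .
\]
Since $\N$ is compact, this forces $\lambda>\frac12$. By compactness of the set of models, the first eigenvalue is at least $\frac{1+\gamma}2$ for a fixed $\gamma\in(0,1]$. Since $w$ has mean zero on each fiber, $W\doteqdot\int_\N w^2d\nu_\N$ satisfies
\[
(\partial_t-\Delta_\xi)W=-2\int_\N|\nabla w|^2d\nu_\N\leq-\frac{1+\gamma}{|t|}\,W .
\]
The oscillation of $v(\cdot,-1)$ on a fiber is at most $D^2$ times the maximum of $|\nabla^2v|$ there. Thus $W(\xi,-1)\leq C(1+|\xi|)^{2p}$, and the maximum principle gives $W\leq C(\rho)|t|^{1+\gamma}$ for $|\xi|\leq\rho+1$. Interior estimates at scale $r$ now give $r^2|\nabla^2w|(\cdot,-r^2)\leq C(\rho)r^{1+\gamma}$. This proves the estimate.

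For an ancient solution with bounded gradient, $s|\nabla^2v|(\cdot,-s^2)$ is bounded independently of $s$, again by interior estimates. Letting $s\to\infty$ gives $\nabla^2v=0$. Since $\N$ is compact, the last assertion follows.
\end{proof}

For a possibly vector-valued solution $u$ of the heat equation on a Type I solution, define
\[
e(z,r)\doteqdot\sup_{y\in\M}\frac{r|\nabla^2u|(y,-r^2)}{(1+d_r(z,y)/r)^p},\qquad
b(z,r)\doteqdot\E_z(r/2)-\E_z(2r)\geq0 .
\]
The next lemma is a local version, for compact fibers, of the sharp splitting estimates in \cite{CJN} and \cite{G2}. It is essential that $b$ occurs to the first power.

\begin{lemma}\label{lem decay}
There is a $\theta\leq\frac14$, with $\theta^{-1}\in\mathbb N$, such that for all $\Gamma,c_0>0$ there are $\eps_0>0$ and $C_0<\infty$ for which the following holds. Let $(z,r)$ be $(k,\eps_0)$-fibered, and let $z_0,\ldots,z_k\in B(z,r)$ be points whose $\xi$-coordinates span a simplex of volume at least $c_0$. Let $u$ be an $\R^k$-valued solution of the heat equation for $t\geq-r^2$, with $|\nabla u|\leq\Gamma$ and $e(z,r)<\infty$. Then
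\[
e(z',\theta r)^2\leq\tfrac12e(z,r)^2+C_0\sum_{j=0}^kb(z_j,r)\quad\text{for all }z'\in B(z,r).
\]
\end{lemma}

\begin{proof}
We may take $r=1$ and $u(z,-1)=0$. Let $\rho\doteqdot2(L+K)$. If $d_1(z,y)\geq\rho$, then $d_\theta(z',y)\geq\frac12d_1(z,y)$ by \eqref{eq distortion}. For such $y$, Lemma \ref{lem standard}(e) gives
\begin{equation}\label{eq far}
\frac{\theta|\nabla^2u|(y,-\theta^2)}{(1+d_\theta(z',y)/\theta)^p}\leq C\theta^{1-2K}(4\theta)^p\,e(z,1)\leq C_1\theta\, e(z,1).
\end{equation}
Applying Lemma \ref{lem standard}(e) also to the remaining points, we get $e(z',\theta)\leq C(\theta)e(z,1)$.

Suppose that for a given $\theta$ the lemma fails along a sequence with $\eps_0=1/i$ and $C_0=i$. Write $e_i$ for $e(z,1)$ and $b_i$ for $\sum_jb(z_j,1)$ in the $i$th counterexample. The last inequality shows that $e_i>0$ and $b_i=o(e_i^2)$. After passing to a subsequence, the solutions converge to a model, and the points $z_j$ converge to points with affinely independent $\xi$-coordinates. By Lemma \ref{lem standard}(e) and interior estimates, we may also assume that $\nabla^2u_i/e_i$ converges smoothly on compact subsets of $\{-1<t<0\}$ to a solution $h$ of the Lichnerowicz heat equation. For $t\in[-\frac12,-\frac14]$ we have $|h|\leq C(1+d_1(z,\cdot))^p$.

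\medskip
\textbf{Claim}. There is a $t_*\in[-\frac12,-\frac14]$ such that $h(t_*)=\nabla^2v$ for some function $v$.

\smallskip
\emph{Proof of the claim}: By Lemma \ref{lem standard}(b), there are $t_i\in[-\frac12,-\frac14]$ such that $\sum_j\int|S_{z_j}|^2d\nu_{z_j}\leq Cb_i$ at time $t_i$. We may assume that $t_i\to t_*$, and we work at time $t_i$. For $1\leq j\leq k$ let $\ell_i^j\doteqdot f_{z_0}-f_{z_j}$. Then $\nabla^2\ell_i^j=S_{z_0}-S_{z_j}$. By the lower bound in Lemma \ref{lem standard}(a),
\[
\|\nabla^2\ell_i^j\|_{L^2(U')}\leq C(U')\sqrt{b_i}=o(e_i)
\]
on each domain $U'=\{|\xi|\leq\rho'\}\times\N$. By \eqref{eq model kernel}, the functions $1,\ell_i^1,\ldots,\ell_i^k$ converge smoothly to a basis of the affine functions of $\xi$.

Let $U\doteqdot\{|\xi|\leq1\}\times\N$, and let $\ell_i$ be the $L^2(U)$-orthogonal projection of $u_i$ onto the span of these functions, taken componentwise. Its coefficients are bounded, because $u_i$ is bounded on $U$. Hence $v_i\doteqdot(u_i-\ell_i)/e_i$ satisfies $\nabla^2v_i\to h(t_*)$ in $L^2_{\rm loc}$. For $\rho'\geq1$ we have, uniformly in $i$,
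\[
\|v_i\|_{W^{2,2}(U')}\leq C(U')\big(\|v_i\|_{L^2(U)}+\|\nabla^2v_i\|_{L^2(U')}\big).
\]
Suppose that $\|v_i\|_{L^2(U)}$ is unbounded. Then $v_i/\|v_i\|_{L^2(U)}$ subconverges in $L^2_{\rm loc}$ to a nonzero function with vanishing Hessian. This function is affine in $\xi$, yet it is orthogonal on $U$ to all affine functions, which is absurd. So $v_i$ subconverges weakly in $W^{2,2}_{\rm loc}$, and its limit $v$ proves the claim.

\medskip
Extend $v$ to $t>t_*$ by the heat equation. Then $h=\nabla^2v$ for $t\geq t_*$, by the uniqueness in Lemma \ref{lem standard}(e). Lemma \ref{lem model heat} now gives
\[
\theta|\nabla^2u_i|(\cdot,-\theta^2)\leq(C_2\theta^\gamma+o(1))\,e_i\quad\text{on }B_1(z,\rho).
\]
The constants $C_1$ and $C_2$ do not depend on $\theta$, $\Gamma$ or $c_0$. If $\theta$ is chosen so that $C_1\theta$ and $C_2\theta^\gamma$ are less than $\frac12$, then this and \eqref{eq far} give $e(z',\theta)\leq\frac12e_i$ for large $i$. That is a contradiction.
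\end{proof}

We fix $\theta$, and from now on a \textbf{scale} is an integer power of $\theta$. In the rest of this section, $o(1)$ denotes a quantity which tends to $0$ with $\eps$, uniformly in the solution and in the ball or cube under consideration.

\begin{lemma}\label{lem coordinates}
Let $(x,1)$ be $(k,\eps)$-fibered, with $\eps$ small. Put
\[
U\doteqdot\Psi\big(\{|\xi|\leq3\sqrt n L\}\times\N\big),\qquad Q_0\doteqdot[-2L,2L]^k .
\]
There is a bounded $\R^k$-valued solution $u$ of the heat equation on $\M\times[-16,0)$ such that $|\nabla u|\leq\Gamma(n)$, $u_0(U)\supset Q_0$, and $\sup_U|u_0-\xi|=o(1)$. As $\eps\to0$, it converges to $\xi$ smoothly on compact subsets of the limit model. Moreover,
\begin{equation}\label{eq lipschitz}
|u_0(z)-u_0(z')|\leq C\big(d_r(z,z')+r\big)\quad\text{for }r\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed cutoff function on $\R^k$ which is supported in the open unit ball and equals $1$ near $0$. Solve the heat equation with $u(\cdot,-16)=\chi(\eps\xi)\xi$, extended by zero. Lemma \ref{lem standard}(d) gives the gradient bound and \eqref{eq lipschitz}. Any limit as $\eps\to0$ solves the heat equation on a model, has bounded gradient and has initial value $\xi$, so it equals $\xi$. Together with $|u_0-u(\cdot,-r^2)|\leq Cr$, this gives $\sup_U|u_0-\xi|=o(1)$. For fixed $q\in\N$, the continuous map $\xi\mapsto u_0(\Psi(\xi,q))$ is therefore uniformly close to the identity on $\{|\xi|\leq3\sqrt nL\}$. By Brouwer's theorem its image contains $Q_0$.
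\end{proof}

We can now prove the main result of this section. A \textbf{chain} joining two points is a finite sequence of balls in which consecutive balls meet, the first contains one of the points, and the last contains the other.

\begin{proposition}\label{prop fibered}
For each scale $\delta<1$ there are $C_\delta<\infty$ and $\eps_\delta>0$ with the following property. Let $\eps\leq\eps_\delta$ and $\mu\in\R$. Let $s$ and $\sigma\leq\theta\delta s$ be scales, and let $(x,s)$ be $(k,\eps)$-fibered. Then there is a finite family $\mathcal F$ of balls $(y,r)$, with $y\in B_s(x,Cs)$ and with $r$ a scale in $[\sigma,\theta s]$, which satisfies \emph{(1)--(3)} below. Here a member of $\mathcal F$ is called \textbf{exceptional} if it is $(\mu,\eps)$-tight and $r>\sigma$.
\begin{enumerate}
\item The sum of $r^k$ over $\mathcal F$ is at most $C_\delta s^k$. The sum over the exceptional members is at most $\delta s^k$.
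\item The family $\mathcal F$ covers $B(x,s)$. For each scale $r\in[\sigma,\theta s]$, the set $B(x,s)$ is also covered by the members of radius at least $r$, together with at most $C(s/r)^k$ balls of radius $r$ which are $(k,\eps)$-fibered.
\item Any two points of $B(x,s)$ are joined by a chain consisting of members of $\mathcal F$ and at most two balls $(y,\theta\delta s)$ with $y\in B(x,s)$. The radii in the chain add up to at most $C_\delta s$, and those of its exceptional members add up to at most $\delta s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $s=1$, and take $u$, $U$ and $Q_0$ from Lemma \ref{lem coordinates}. By interior estimates, $|\nabla^2u|\leq C|t|^{-1/2}$ for $t\geq-4$. The compact set $X\doteqdot U\cap u_0^{-1}(Q_0)$ contains $B(x,1)$ and is mapped onto $Q_0$ by $u_0$. Choose a Borel map $a\mapsto z_a$ from $Q_0$ to $X$ with $u_0(z_a)=a$.

For each scale $r\leq\theta$, divide $Q_0$ into closed cubes of side $r$. For such a cube $Q$, let $r_Q\doteqdot r$, let $|Q|\doteqdot r^k$, let $X_Q\doteqdot X\cap u_0^{-1}(Q)$, and fix a point $z_Q\in X_Q$. (If $k=0$, there is one cube for each $r$.) Define the $k\times k$ matrix
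\[
G(z,r)\doteqdot\int_\M\langle\nabla u^i,\nabla u^j\rangle\,d\nu_z\Big|_{t=-r^2}.
\]
Call $Q$ \emph{good} if $r_Q>\sigma$, the ball $(z_Q,r_Q)$ is $(\mu,\eps)$-tight, and $|G(z_Q,r_Q)-I|\leq\frac12$. Let $\mathcal T$ be the smallest family of cubes which contains all cubes of side $\theta$ and all children of its own good members. The members of $\mathcal T$ which are not good are its \emph{leaves}. They tile $Q_0$, and we let $\mathcal F$ consist of the corresponding balls $(z_Q,r_Q)$. Below, all cubes belong to $\mathcal T$.

\medskip
\textbf{Step 1}. \emph{For every $Q$ we have}
\begin{equation}\label{eq inclusion}
X_Q\subset B(z_Q,r_Q),
\end{equation}
\emph{and if $Q$ is good, then $(z_Q,r_Q)$ is $(k,\eps)$-fibered for the given $k$.}

We argue by induction on the generation, with $\eps$ small independently of the generation. For cubes of side $\theta$, \eqref{eq inclusion} follows from $\sup_U|u_0-\xi|=o(1)$ and $\diam_\theta\N\leq D\theta$. A good cube has the same $k$ as its parent, or as $(x,1)$ if its side is $\theta$. This holds by compactness, since models with different values of $k$ are not isometric.

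Let $Q$ be good, of side $r$, and let $\xi_Q$ be the $\R^k$-coordinate of the fibered ball $(z_Q,r)$. We claim that on $B(z_Q,r)$
\begin{equation}\label{eq affine}
r^{-1}u_0=A\xi_Q+\text{const}+o(1),\quad\text{where }AA^T=G(z_Q,r)+o(1).
\end{equation}
Indeed, along any sequence with $\eps\to0$, the rescaled functions $r^{-1}(u-u(z_Q,-r^2))$ subconverge on a model to a solution with bounded gradient. If $r\to0$, the limit is ancient, so it is affine by Lemma \ref{lem model heat}. If $r$ is bounded below, the limit is affine by Lemma \ref{lem coordinates}. Parts (a) and (d) of Lemma \ref{lem standard} then give \eqref{eq affine}.

Since $|G(z_Q,r)-I|\leq\frac12$, it follows that for $z,z'\in B(z_Q,r)$,
\[
d_{\theta r}(z,z')\leq2|u_0(z)-u_0(z')|+(D+1)\theta r .
\]
If $z,z'\in X_{Q'}$ for a child $Q'$ of $Q$, then the right side is less than $L\theta r$. So \eqref{eq inclusion} passes from $Q$ to its children.

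\medskip
\textbf{Step 2}. \emph{With $e(Q)\doteqdot e(z_Q,r_Q)$, we have}
\begin{equation}\label{eq carleson}
\sum_{Q\in\mathcal T}|Q|\,e(Q)^2=o(1).
\end{equation}

We may assume that $k\geq1$. Let $Q$ be good, of side $r$. Consider the $k+1$ subcubes of $Q$ of side $r/(10k)$ placed at one vertex and at its $k$ neighboring vertices. In these choose points $a_0,\ldots,a_k$ at which $b(z_a,r)$ is at most its average over the subcube. The $a_j$ span a simplex of volume at least $cr^k$. By \eqref{eq inclusion} and \eqref{eq affine}, the points $z_{a_j}$ satisfy the hypothesis of Lemma \ref{lem decay} with a fixed $c_0$. Hence each child $Q'$ of $Q$ satisfies
\[
e(Q')^2\leq\tfrac12e(Q)^2+\frac{C}{|Q|}\int_Qb(z_a,r)\,da .
\]
Cubes of side $\theta$ have $e(Q)=o(1)$, because $\nabla^2u(\cdot,-\theta^2)$ is uniformly bounded and tends to zero on compact sets. Multiply the displayed inequality by $|Q'|$, sum, and absorb the first term on the right. We obtain
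\[
\sum_{Q\in\mathcal T}|Q|\,e(Q)^2\leq o(1)+C\int_{Q_0}\ \sum_{Q\ni a,\ Q\text{ good}}b(z_a,r_Q)\,da .
\]
For almost every $a$, the good cubes containing $a$, if there are any, have sides $\theta,\theta^2,\ldots,\theta^J$. By monotonicity of the entropy, the inner sum is at most $\E_{z_a}(\theta^J/2)-\E_{z_a}(2\theta)$. The point $z_a$ lies in $(\mu,\eps)$-tight balls of radii $\theta^J$ and $\theta$. By compactness and Lemma \ref{lem spine}(b), both entropies are therefore $\mu+o(1)$. This proves \eqref{eq carleson}.

\medskip
\textbf{Step 3}. \emph{Proof of \emph{(1)} and \emph{(2)}.}

We have $\Box\langle\nabla u^i,\nabla u^j\rangle=-2\langle\nabla^2u^i,\nabla^2u^j\rangle$. For $z\in B(z_Q,r_Q)$, parts (a) and (e) of Lemma \ref{lem standard} then give
\[
|G(z,\theta r_Q)-G(z,r_Q)|\leq C\int_{-r_Q^2}^{-\theta^2r_Q^2}\int_\M|\nabla^2u|^2d\nu_z\,dt\leq Ce(Q)^2 .
\]
Also $G(z,\theta)=I+o(1)$ for $z\in X$. An exceptional leaf $P$ has $|G(z_P,r_P)-I|>\frac12$. By \eqref{eq inclusion} we may apply the last estimate with $z=z_P$ to all ancestors $Q$ of $P$, and we get $\sum_{Q\supsetneq P}e(Q)^2\geq c$. The leaves have disjoint interiors, so \eqref{eq carleson} gives
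\begin{equation}\label{eq exceptional}
\sum_{P\text{ exceptional}}|P|\leq C\sum_{Q\in\mathcal T}|Q|\,e(Q)^2=o(1).
\end{equation}
Since the sum of $|P|$ over all leaves is $(4L)^k$, this proves (1). The cube $Q_0$ is covered by the leaves, and also by the leaves of side at least $r$ together with the good cubes of side $r$. So (2) follows from Step 1.

\medskip
\textbf{Step 4}. \emph{Proof of \emph{(3)}.}

If $k=0$, then $\mathcal F$ is a single ball, which is not exceptional and contains $B(x,1)$. Let $k\geq1$, let $y,y'\in B(x,1)$, and put $a\doteqdot u_0(y)$ and $a'\doteqdot u_0(y')$. For $w\in\R^k$ with $|w|\leq\theta\delta$, the segment $I_w$ from $a+w$ to $a'+w$ lies in $Q_0$. If $\eps$ is small depending on $\delta$, then $z_{a+w}\in B(y,\theta\delta)$ and $z_{a'+w}\in B(y',\theta\delta)$, since $\sup_U|u_0-\xi|=o(1)$.

The set of those $w$ for which $I_w$ meets a given cube of side $r$ has measure at most $Cr^{k-1}$. Averaging over $w$ and using \eqref{eq exceptional}, we find a $w$ for which
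\[
\sum_{P\cap I_w\neq\emptyset}r_P\leq C(\delta)\qquad\text{and}\qquad\sum_{P\cap I_w\neq\emptyset,\ P\text{ exceptional}}r_P\leq C(\delta)\,o(1),
\]
where $P$ runs over the leaves. From the leaves meeting $I_w$, select a sequence of distinct ones leading from $a+w$ to $a'+w$ in which consecutive cubes share a point. If $\bar a$ is such a shared point, then $z_{\bar a}$ lies in both of the corresponding balls, by \eqref{eq inclusion}. Adding the balls $(y,\theta\delta)$ and $(y',\theta\delta)$ gives the required chain.
\end{proof}

\section{Covering and distance estimates for Type I solutions}

Fix a Type I solution with $T>1$ and a set $\Omega\subset\M$. Constants may now depend on both. A \textbf{blow-up limit over} $\Omega$ is a smooth limit of $(\M,s_i^{-2}g(s_i^2t),x_i)$, where $s_i\to0$ and $B_{s_i}(x_i,\Lambda_is_i)\subset\Omega$ for some $\Lambda_i\to\infty$. By \eqref{eq distortion} and a diagonal argument, the class of these limits is closed under change of base point, parabolic rescaling and pointed limits. Together with Theorem \ref{thm CL}, this gives:
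\begin{equation}\label{eq reduction}
\begin{minipage}{0.85\textwidth}
\emph{If $\R^k\times\N$ is a blow-up limit over $\Omega$, where $\N$ is a noncompact shrinking GRS in canonical form, then some blow-up limit over $\Omega$ splits off $\R^{k+1}$.}
\end{minipage}
\end{equation}
For $X\subset\M$, let $\Cov_r(X)$ be the least number of balls $B(y,r)$ needed to cover $X$.

\begin{theorem}\label{thm covering}
Let $m\geq0$ be an integer such that no blow-up limit over $\Omega$ splits off $\R^{m+1}$. Given $\eps_1>0$, let $Z_r$ be the set of $y\in\M$ for which $(y,r)$ is not $(m,\eps_1)$-fibered. There is a $\Theta<\infty$ such that, whenever $\sigma\leq s$ are scales, $4Ls\leq1$ and $B_s(x,4Ls)\subset\Omega$, we have
\begin{gather}
\diam_\sigma B(x,s)\leq\Theta s,\label{eq diam}\\
\sigma^m\Cov_\sigma\big(B(x,s)\big)+\sum_{\sigma\leq r\leq s}r^m\Cov_r\big(B(x,s)\cap Z_r\big)\leq\Theta s^m,\label{eq cover}
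\end{gather}
where the sum is over scales $r$.
\end{theorem}

\begin{proof}
We prove the two estimates together. Let $\Phi_\sigma(x,s)$ denote the left side of \eqref{eq diam} or of \eqref{eq cover}, and let $\alpha=1$ or $\alpha=m$, respectively. All radii below are scales. By bounded geometry there is an increasing function $\omega$ such that
\begin{equation}\label{eq trivial}
\Phi_\sigma(x,s)\leq\omega(s/\sigma)\,s^\alpha .
\end{equation}
Moreover, if $B(x,s)$ is covered by finitely many balls $(y_j,r_j)$ with $\sigma\leq r_0\leq r_j\leq s$, then
\begin{equation}\label{eq subadditive}
\Phi_\sigma(x,s)\leq\sum_j\Phi_\sigma(y_j,r_j)+\omega(s/r_0)\,s^\alpha .
\end{equation}
For the diameter this holds because $B(x,s)$ is connected. For \eqref{eq cover}, the last term accounts for the scales $r>r_0$.

\medskip
\textbf{Step 1}. \emph{The induction.}

For $\Lambda\geq4L$, say that $(x,s)$ is \textbf{$(\mu,\Lambda)$-admissible} if
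\[
\Lambda s\leq1,\qquad B_s(x,\Lambda s)\subset\Omega,\qquad\E_z(\Lambda s)\geq\mu\ \text{ for all }z\in B_s(x,\Lambda s).
\]
In this case \eqref{eq distortion} and the monotonicity of the entropy show that
\begin{equation}\label{eq inherit}
(y,r)\text{ is }(\mu,\Lambda')\text{-admissible if }y\in B_s(x,\Lambda s/2),\ r\leq s,\ \Lambda'r\leq\Lambda s/4 .
\end{equation}
Let $\Theta_\sigma(\mu,\Lambda)$ be the supremum of $s^{-\alpha}\Phi_\sigma(x,s)$ over all $(\mu,\Lambda)$-admissible balls with $s\geq\sigma$, or zero if there are none. It is finite by \eqref{eq trivial}. Let $P(\mu)$ be the statement that $\sup_\sigma\Theta_\sigma(\mu,\Lambda)<\infty$ for some $\Lambda$.

If $P(\mu)$ holds, then it holds with $\Lambda=4L$. To see this, cover a $(\mu,4L)$-admissible ball by a bounded number of balls of a fixed smaller relative radius, and use \eqref{eq trivial}, \eqref{eq subadditive} and \eqref{eq inherit}. Since the entropy is bounded below, it therefore suffices to prove $P(\mu)$ for all $\mu$.

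Now $P(\mu)$ is vacuous for $\mu>0$, and it implies $P(\mu')$ for all $\mu'>\mu$. Suppose that $\mu_*\doteqdot\inf\{\mu:P(\mu)\text{ holds}\}$ is finite. Call a ball \emph{$\eta$-admissible} if it is $(\mu_*-\eta,1/\eta)$-admissible, and write $\Theta_{\sigma,\eta}\doteqdot\Theta_\sigma(\mu_*-\eta,1/\eta)$. We shall bound $\Theta_{\sigma,\eta}$ independently of $\sigma$ for some $\eta>0$, which contradicts the definition of $\mu_*$.

\medskip
\textbf{Step 2}. \emph{Given $\eps,\zeta>0$, there is a $C<\infty$ such that, for all sufficiently small $\eta$, every $\eta$-admissible ball $(x,s)$ which is not $(\mu_*,\eps)$-tight satisfies}
\begin{equation}\label{eq not tight}
\Phi_\sigma(x,s)\leq(C+\zeta\,\Theta_{\sigma,\eta})\,s^\alpha\quad\text{\emph{for all }}\sigma\leq s .
\end{equation}

Suppose that this fails with $C=i$, for some $\eta_i\to0$, some balls $(x_i,s_i)$ and some $\sigma_i$. Then $\sigma_i/s_i\to0$ by \eqref{eq trivial}. After rescaling by $s_i$, a subsequence converges to a blow-up limit $(\M_\infty,g_\infty(t),x_\infty)$ over $\Omega$, on which $\E_z(r)\geq\mu_*$ for all $z$ and $r$. Let
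\[
\mathcal S\doteqdot\{z\in\M_\infty:\E_z\equiv\mu_*\}.
\]

First consider a point $z\notin\mathcal S$. Choose $r_0$ and $\mu_z$ with $\E_z(r_0)>\mu_z>\mu_*$. We claim that there is a scale $r_z\leq\theta$ such that $\E_{z'}(4Lr_z)>\mu_z$ for all $z'$ in the closure of $B_{r_z}(z,4Lr_z)$. If not, there are $r_j\to0$ and points $z_j$ with $d_{r_j}(z,z_j)\leq4Lr_j$ and $\E_{z_j}(r_0)\leq\mu_z$. By \eqref{eq distortion}, the $z_j$ subconverge to a point $z'$ with $d_r(z,z')\leq Kr$ for all $r$. The uniqueness in Lemma \ref{lem standard}(a) gives $H_{z'}=H_z$. Then $\E_z(r_0)=\E_{z'}(r_0)\leq\mu_z$, which is false.

For large $i$, the ball in $\M$ corresponding to $(z,r_z)$ is thus $(\mu_z,4L)$-admissible. By $P(\mu_z)$, the value of $\Phi_{\sigma_i}$ on it is at most $C_zs_i^\alpha$, with $C_z$ independent of $i$. On the other hand, by \eqref{eq inherit}, any fixed ball in $\M_\infty$ of radius $r\leq\theta$ corresponds for large $i$ to an $\eta_i$-admissible ball. The value of $\Phi_{\sigma_i}$ on that ball is at most $\Theta_{\sigma_i,\eta_i}(rs_i)^\alpha$.

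Next suppose that $\mathcal S\neq\emptyset$. By Lemma \ref{lem spine}(a), $\M_\infty=\R^k\times\N$, and there is a $q\in\N$ such that
\begin{equation}\label{eq spine}
\mathcal S\subset\R^k\times\{q':d_r(q,q')\leq Dr\}\quad\text{for every }r>0 .
\end{equation}
If $\N$ were compact, then $\M_\infty$ would be a model with entropy $\mu_*$, and $(x_i,s_i)$ would be $(\mu_*,\eps)$-tight for large $i$. So $\N$ is noncompact, and $k\leq m-1$ by \eqref{eq reduction}.

In each of the two cases we now choose a compact set $\mathcal K\subset\M_\infty$, and we cover $\mathcal K\cap\mathcal S$ by finitely many balls of radius $r\leq\theta$ with $\sum r^\alpha\leq\zeta$.

For \eqref{eq cover}, let $\mathcal K$ be the closure of $B(x_\infty,1)$. By \eqref{eq spine}, $\mathcal K\cap\mathcal S$ is covered by at most $Cr^{-k}$ balls of radius $r$. Since $k<m$, a small $r$ will do.

For \eqref{eq diam}, choose $y_i,y_i'\in B(x_i,s_i)$ whose $d_{\sigma_i}$-distance is within $s_i$ of the diameter. We may assume that they converge to points $y$ and $y'$. If $\mathcal S=\emptyset$, let $\mathcal K$ be any path from $y$ to $y'$. Otherwise write $y=(\xi,q_1)$ and $y'=(\xi',q_2)$, and choose $q_*\in\N$ with $d_1(q,q_*)>D$. Let $\mathcal K$ be a path which runs from $y$ to $(\xi,q_*)$ in $\{\xi\}\times\N$, then to $(\xi',q_*)$ in $\R^k\times\{q_*\}$, and then to $y'$ in $\{\xi'\}\times\N$. By \eqref{eq spine}, for every $r$ the set $\mathcal K\cap\mathcal S$ is covered by the two balls of radius $r$ centered at $(\xi,q)$ and $(\xi',q)$. Again a small $r$ will do.

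The rest of $\mathcal K$ is compact and disjoint from $\mathcal S$, so it is covered by finitely many of the balls $(z,r_z)$. For large $i$, the corresponding balls in $\M$ cover $B(x_i,s_i)$ in the first case, and a path from $y_i$ to $y_i'$ in the second. Adding the estimates for these balls as in \eqref{eq subadditive}, we obtain \eqref{eq not tight} for $(x_i,s_i)$ with a constant $C$ independent of $i$. This is a contradiction.

\medskip
\textbf{Step 3}. \emph{Tight balls.}

Fix a scale $\delta\leq\frac18$, and take $C_\delta\geq1$ and $\eps_\delta$ from Proposition \ref{prop fibered}. By compactness we can choose $\eps\leq\eps_\delta$ so small that:
\begin{itemize}
\item if $(y,r)$ is $(m,\eps)$-fibered, then $B(y,r)\cap Z_r=\emptyset$;
\item for small $\eta$, every $\eta$-admissible ball which is $(k,\eps)$-fibered has $k\leq m$.
\end{itemize}
Apply Step 2 with this $\eps$ and with $\zeta\doteqdot1/(4C_\delta)$, and fix a sufficiently small $\eta$. Let $(x,s)$ be $\eta$-admissible, and let $\sigma\leq s$. We claim that
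\begin{equation}\label{eq absorb}
\Phi_\sigma(x,s)\leq\big(C+\tfrac12\Theta_{\sigma,\eta}\big)s^\alpha,
\end{equation}
with $C$ independent of $x$, $s$ and $\sigma$. By \eqref{eq trivial} and Step 2, we may assume that $\sigma\leq\theta\delta s$ and that $(x,s)$ is $(k,\eps)$-fibered, where $k\leq m$.

Apply Proposition \ref{prop fibered} with $\mu=\mu_*$. All the balls in $\mathcal F$, and the two additional balls in its part (3), are $\eta$-admissible by \eqref{eq inherit}. On each of them, therefore, $\Phi_\sigma\leq\Theta_{\sigma,\eta}r^\alpha$. On the members of $\mathcal F$ which are not exceptional we have the better bound $\Phi_\sigma\leq(C+\zeta\Theta_{\sigma,\eta})r^\alpha$, by \eqref{eq trivial} if $r=\sigma$ and by Step 2 otherwise.

For \eqref{eq diam}, part (3) of the proposition gives
\[
\Phi_\sigma(x,s)\leq(C+\zeta\Theta_{\sigma,\eta})C_\delta s+(\delta+2\theta\delta)\Theta_{\sigma,\eta}s,
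\]
which implies \eqref{eq absorb}.

For \eqref{eq cover} we use part (2). If $k=m$, the additional fibered balls of radius $r$ miss $Z_r$. If $k<m$, they contribute at most $C\sum_{r\leq s}r^m(s/r)^k\leq Cs^m$ in total. The term with $r=s$ is at most $s^m$. Since $r^m\leq s^{m-k}r^k$, part (1) gives
\[
\Phi_\sigma(x,s)\leq Cs^m+\sum_{(y,r)\in\mathcal F}\Phi_\sigma(y,r)\leq Cs^m+(C+\zeta\Theta_{\sigma,\eta})C_\delta s^m+\delta\,\Theta_{\sigma,\eta}s^m,
\]
and again \eqref{eq absorb} follows.

Taking the supremum in \eqref{eq absorb} and using that $\Theta_{\sigma,\eta}$ is finite, we get $\Theta_{\sigma,\eta}\leq2C$ for all $\sigma$. Thus $P(\mu_*-\eta)$ holds, and we have the desired contradiction.
\end{proof}

\begin{corollary}\label{cor limit}
\emph{(a)} As $\sigma\to0$, the distances $d_\sigma$ converge, uniformly on compact sets, to a continuous pseudometric $d_0$ on $\M$. Let $\pi$ be the projection onto the associated metric space. Then $\pi(B(x,s))$ has diameter at most $Cs$ for all $x$ and all small scales $s$.

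\emph{(b)} Suppose that blow-up limits over $\Omega$ exist, and let $k$ be the largest number of lines split off by one of them. Then $k\neq n-1$, and there is a compact set $U\subset\Omega$ such that $\Cov_\sigma(U)\geq c\,\sigma^{-k}$ for all small $\sigma$ and $\mathcal H^k(\pi(U))>0$.
\end{corollary}

\begin{proof}
(a) By \eqref{eq distortion}, $d_\sigma-K\sigma$ is nondecreasing as $\sigma$ decreases. Apply Theorem \ref{thm covering} with $\M$ in place of $\Omega$ and with $m=n$. It gives $\diam_\sigma B(x,s)\leq(\Theta+K)s$ for all real $\sigma\in(0,s]$. Since the sets $B(x,s)$ are open and $\M$ is connected, the functions $d_\sigma$ are locally bounded and equicontinuous. The assertions follow.

(b) Take a blow-up limit which splits off $\R^k$, and a point $z$ in it. Since $\E_z(r)$ converges as $r\to0$, a further blow-up at $z$ has constant entropy at its base point. It also splits off $\R^k$. By Lemma \ref{lem spine}(a), \eqref{eq reduction} and the maximality of $k$, it is a model with Euclidean factor $\R^k$. In particular $k\neq n-1$.

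Hence for any $\eps>0$ there is a $(k,\eps)$-fibered ball for which the set $U$ of Lemma \ref{lem coordinates} lies in $\Omega$. The image $u_0(U)$ contains a cube. By \eqref{eq lipschitz}, $u_0$ maps each ball $B(y,\sigma)$ into a set of diameter at most $C\sigma$, and it is Lipschitz with respect to $d_0$. Both lower bounds follow.
\end{proof}

We record the consequence for closed manifolds. For $n=3$, diameter bounds and Gromov--Hausdorff convergence were obtained in \cite{G3}, \cite{FL} and \cite{Li}, in the last two without a Type I assumption.

\begin{corollary}\label{cor closed}
Let $g(t)$, $t\in[0,T)$, be a Ricci flow on a closed manifold $\M^n$ with $|\Rm|\leq A/(T-t)$, where $T<\infty$. Then there are an integer $k\in\{0,\ldots,n-2\}\cup\{n\}$ and a constant $C$ such that
\[
C^{-1}(T-t)^{(n-k)/2}\leq\Vol(\M,g(t))\leq C(T-t)^{(n-k)/2}.
\]
As $t\to T$, the spaces $(\M,g(t))$ converge in the Gromov--Hausdorff sense to a compact metric space with positive and finite $k$-dimensional Hausdorff measure.
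\end{corollary}

\begin{proof}
By Perelman's noncollapsing theorem (\cite{Per}) and Shi's estimates, a final segment of the flow is, after translation and rescaling, a Type I solution defined for a time longer than $1$. Take $\Omega=\M$, and let $k$ be as in Corollary \ref{cor limit}(b). Cover $\M$ by finitely many balls of a fixed small scale. Theorem \ref{thm covering} and Corollary \ref{cor limit} show that $\Cov_\sigma(\M)$ is comparable to $\sigma^{-k}$ for small scales $\sigma$. By \eqref{eq type I}, the volume at time $-\sigma^2$ is comparable to $\sigma^n\Cov_\sigma(\M)$, and it changes by a bounded factor between consecutive scales. The last assertion follows from the covering bound and Corollary \ref{cor limit}.
\end{proof}

\section{Structure at infinity of shrinking GRS with bounded curvature}

Let $(\M^n,g,f)$ be a complete noncompact shrinking GRS with bounded curvature. Its canonical form is an ancient Type I solution. Put $R_0\doteqdot\sup R$ and $c_*\doteqdot R_0+1$. Along the flow of $\nabla f$ we have
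\begin{equation}\label{eq f flow}
f-R_0\leq\frac{d}{da}f\leq f .
\end{equation}
So $f$ has no critical points in $\{f\geq c_*\}$, and the ends of $\M$ may be identified with the finitely many components of $\{f>c_*\}$. A \textbf{limit at infinity} of an end $E$ is a smooth limit of $(\M,g(t),y_i)$, where $y_i\in E$ and $y_i\to\infty$. We now come to our main theorem.

\begin{theorem}\label{thm main}
Let $(\M^n,g,f)$ be a complete noncompact shrinking GRS with bounded curvature, and let $O$ be a minimum point of $f$. Let $E$ be an end, and let $k$ be the largest number of lines split off by a limit at infinity of $E$. Then $k\in\{1,\ldots,n-2\}\cup\{n\}$, and the following hold.
\begin{enumerate}
\item There is a constant $C$ such that, for all large $\rho$,
\[
C^{-1}\rho^k\leq\Vol\big(E\cap B_g(O,\rho)\big)\leq C\rho^k .
\]
\item For $\eps>0$, let $E_\eps$ be the set of $y\in E$ at which the canonical form is not $\eps$-close to the product of $\R^k$ with a compact shrinking GRS \emph{(}a point if $k=n$\emph{)}, in the sense that $(y,1)$ is not $(k,\eps)$-fibered. Then
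\[
\int_{E_\eps}\big(1+d(O,y)\big)^{-k}\,d\!\Vol(y)<\infty .
\]
In particular, $\Vol(E_\eps\cap B_g(O,\rho))=o(\rho^k)$.
\item As $\lambda\to\infty$, the spaces $(\M,\lambda^{-2}g,O)$ converge in the pointed Gromov--Hausdorff sense to a metric cone over a compact metric space. The limit of $E$ is a subcone with positive and locally finite $k$-dimensional Hausdorff measure.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F(x,t)\doteqdot|t|f(\varphi_t(x))$. By \eqref{eq soliton}, we have $\partial_tF=-R\circ\varphi_t$ and $|\nabla\sqrt F|_{g(t)}\leq\frac12$. Hence $F(\cdot,t)$ converges uniformly to a function $F_0$ as $t\to0$, and
\begin{equation}\label{eq F}
f-R_0\leq F(\cdot,t)\leq f\quad\text{for }t\in[-1,0).
\end{equation}
Put $c_1\doteqdot(\sqrt{c_*}+1)^2+R_0$ and $c_2\doteqdot\theta^{-2}c_1+R_0$, and consider the compact set
\[
\mathcal A\doteqdot E\cap\{c_1\leq f\leq c_2\}.
\]
If $x\in\mathcal A$, $s\leq1$ and $y\in B_s(x,1)$, then
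\[
\sqrt{f(y)}\geq\sqrt{F(y,-s^2)}\geq\sqrt{F(x,-s^2)}-\tfrac12>\sqrt{c_*}.
\]
Since balls are connected, $B_s(x,1)\subset E$.

The map $\varphi_{-s^2}$ is an isometry from the solution $s^{-2}g(s^2t)$ to the solution $g(t)$. By \eqref{eq f flow}, it pushes $E$ to infinity as $s\to0$. Conversely, any sequence $y_i\to\infty$ in $E$ is eventually of the form $\varphi_{-s_i^2}(x_i)$ with $x_i\in\mathcal A$ and $s_i\to0$. So the blow-up limits over $\Omega=E$ are exactly the limits at infinity of $E$. Theorem \ref{thm CL} gives $k\geq1$, and Corollary \ref{cor limit}(b) gives $k\neq n-1$.

\medskip
\emph{Proof of \emph{(1)} and \emph{(2)}.} Cover $\mathcal A$ by finitely many balls of a fixed small scale, and apply Theorem \ref{thm covering} with $m=k$ and $\eps_1=\eps$. For $\sigma_j\doteqdot\theta^j$, $j\geq 0$, we obtain
\begin{equation}\label{eq annulus}
\Cov_{\sigma_j}(\mathcal A)\leq C\sigma_j^{-k}\qquad\text{and}\qquad\sum_j\sigma_j^k\Cov_{\sigma_j}(\mathcal A\cap Z_{\sigma_j})<\infty .
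\end{equation}
By \eqref{eq F}, the image of $\mathcal A$ under $\varphi_{-\sigma_j^2}$ contains
\[
\mathcal A_j\doteqdot E\cap\{c_1\sigma_j^{-2}\leq f\leq c_1\sigma_{j+1}^{-2}\}.
\]
This map takes balls of radius $\sigma_j$ to $g$-balls of radius $L$, whose volumes are bounded, and the preimage of $E_\eps$ lies in $Z_{\sigma_j}$. Therefore
\[
\Vol(\mathcal A_j)\leq C\sigma_j^{-k}\qquad\text{and}\qquad\sum_j\sigma_j^k\Vol(\mathcal A_j\cap E_\eps)<\infty .
\]
By \eqref{eq f growth}, these give the upper bound in (1) and the integral bound in (2). The last assertion of (2) follows by dominated convergence.

For the lower bound, take the compact set $U\subset E$ from Corollary \ref{cor limit}(b). For small $\sigma$, the set $\varphi_{-\sigma^2}(U)$ lies far out in $E$ and within $B_g(O,C/\sigma)$. It cannot be covered by fewer than $c\,\sigma^{-k}$ $g$-balls of radius $L$. So $E\cap B_g(O,C/\sigma+1)$ contains at least $c\,\sigma^{-k}$ disjoint unit balls, each of volume at least $\kappa$.

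\medskip
\emph{Proof of \emph{(3)}.} The point $O$ is fixed by $\varphi_t$, so $(\M,\sigma^2g,O)$ is isometric to $(\M,g(-\sigma^2),O)$. By \eqref{eq f growth},
\[
\big|d_\sigma(O,\cdot)-2\sqrt{F(\cdot,-\sigma^2)}\big|\leq5n\sigma .
\]
By \eqref{eq F}, the $d_\sigma$-balls of a fixed radius about $O$ thus stay in a fixed compact set. Corollary \ref{cor limit}(a) now shows that $(\M,d_\sigma,O)$ converges in the pointed Gromov--Hausdorff sense to the proper metric space $(\pi(\M),d_0,\pi(O))$. Write $|x|\doteqdot d_0(O,x)=2\sqrt{F_0(x)}$. From $d_\sigma(\psi_ax,\psi_ay)=e^{a/2}d_{\sigma e^{-a/2}}(x,y)$ we get
\begin{equation}\label{eq homothety}
d_0(\psi_ax,\psi_ay)=e^{a/2}d_0(x,y).
\end{equation}

To see that the limit is a metric cone, we follow the idea of Li and Zhang (\cite{LZ2}) of proving a one-sided inequality and then using \eqref{eq homothety}. Let $\beta$ be a unit speed minimal $g$-geodesic of length $\ell$ from $x$ to $y$. Since the curvature is bounded, the second variation formula gives $\int_0^\tau\Rc(\beta',\beta')\leq C$ for all $\tau\leq\ell$. Integrating \eqref{eq soliton} twice along $\beta$, we get
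\[
-\ell\,\langle\nabla f,\beta'(0)\rangle\geq f(x)-f(y)+\tfrac14\ell^2-C\ell .
\]
By the first variation formula, for any $x,y$ and almost every $a$,
\[
\frac{d}{da}d(\psi_ax,y)^2\geq2f(\psi_ax)-2f(y)+\tfrac12d(\psi_ax,y)^2-Cd(\psi_ax,y).
\]
Apply this to the images of $x$ and $\psi_by$ under $\varphi_{-\sigma^2}$, multiply by $\sigma^2$, and let $\sigma\to0$. For the function
\[
J(a,b)\doteqdot d_0(\psi_ax,\psi_by)^2-e^a|x|^2-e^b|y|^2
\]
we obtain $\partial_aJ\geq\frac12J$ in the sense of distributions. By symmetry, $\partial_bJ\geq\frac12J$. But \eqref{eq homothety} gives $\partial_aJ+\partial_bJ=J$, so both inequalities are equalities. Hence $J(a,b)=e^{(a+b)/2}J(0,0)$.

This is the law of cosines. The orbits of $\psi_a$ in $\pi(\M)$ are rays from $\pi(O)$, and the comparison angle between two of them is constant. That angle is therefore the Alexandrov angle, which satisfies the triangle inequality. Thus $\pi(\M)$ is the metric cone over its unit sphere, which is compact.

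The limit of $E$ consists of the vertex and the dilates of $\pi(\mathcal A)$. By \eqref{eq f flow}, each integral curve in $E$ spends a time at least $a_0\doteqdot\log(c_2/c_1)$ in $\mathcal A$. So it suffices to use the dilates by the factors $e^{ja_0/2}$, $j\in\mathbb Z$. The set $\pi(\mathcal A)$ is bounded away from the vertex by \eqref{eq F}, and it has finite $\mathcal H^k$-measure by \eqref{eq annulus} and Corollary \ref{cor limit}(a). Summing a geometric series, we see that $\mathcal H^k$ is locally finite on the subcone. It is positive because the subcone contains $\pi(U)$.
\end{proof}

\begin{corollary}
Let $E$ be an end of a complete shrinking GRS with bounded curvature, and let $V(\rho)\doteqdot\Vol(E\cap B_g(O,\rho))$.

\emph{(a)} If $\liminf_{\rho\to\infty}\rho^{-n}V(\rho)=0$, then $V(\rho)\leq C\rho^{n-2}$ for large $\rho$.

\emph{(b)} If $\liminf_{\rho\to\infty}\rho^{-2}V(\rho)=0$, then $V$ grows linearly, and every limit at infinity of $E$ is the product of $\R$ with a compact shrinking GRS.
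\end{corollary}

\begin{proof}
Part (a) is immediate from Theorem \ref{thm main}. In (b) we have $k=1$, and it suffices to show that each $E_\eps$ is bounded. By compactness and self-similarity there is an $\eps'>0$ such that, if $y\in E_\eps$ is far out, then the unit neighborhood of the curve $\psi_a(y)$, $0\leq a\leq1$, lies in $E_{\eps'}$. By \eqref{eq f growth} and \eqref{eq f flow}, this neighborhood has volume at least $c\,d(O,y)$, and the distances of its points from $O$ are comparable to $d(O,y)$. It therefore contributes a definite amount to the integral in Theorem \ref{thm main}(2) for $\eps'$. This cannot happen along a divergent sequence of points $y$.
\end{proof}

\begin{remark}
In dimension $4$, bounded scalar curvature implies bounded curvature, by Munteanu and Wang \emph{(\cite{MW2})}. So every end of a $4$-dimensional shrinking GRS with bounded scalar curvature has exactly linear, quadratic or quartic volume growth.
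\end{remark}

\textbf{Example}. Every value of $k$ allowed by Theorem \ref{thm main} occurs, on $\R^k\times\mathcal S^{n-k}$ or on $\R^n$. The soliton of \cite{BCCD} has $k=2$, although it does not split. The sets $E_\eps$ need not be bounded. Indeed, let $\N$ be a nonflat asymptotically conical soliton of Feldman, Ilmanen and Knopf (\cite{FIK}). Then $\N\times\N$ has $k=n$, but its limits along a slice $\{q\}\times\N$ are products of $\N$ with a Euclidean space.

\section{Standard heat kernel estimates}\label{sec standard}

Here we prove Lemma \ref{lem standard}. The arguments are well known. For closed manifolds, conjugate heat kernels based at a Type I singular time were studied by Mantegazza and M\"uller (\cite{MM}).

Let $H(z,t;y,t')$, $t'<t<0$, be the heat kernel. Since the curvature is bounded on compact time intervals, it has unit mass in $y$, and it represents the solutions of polynomial growth. We first show that
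\begin{equation}\label{eq tail}
\int_{\{d_s(z,\cdot)\geq\rho s\}}H(z,t;\cdot,-s^2)\,d\!\Vol\leq Ce^{-\rho^2/8}\quad\text{for }-s^2<t<0 .
\end{equation}
Let $\chi$ be smooth and convex, with $\chi=2$ on $[0,1]$ and $\chi(\tau)=\tau$ for $\tau\geq3$. Put
\[
\varrho\doteqdot\sqrt{|t|}\,\chi\big(d_{g(t)}(z,\cdot)/\sqrt{|t|}\big).
\]
By \cite[Lemma 8.3(a)]{Per}, we have $|\nabla\varrho|\leq1$ and $\Box\varrho\geq-C|t|^{-1/2}$ in the barrier sense. So for $\lambda\geq0$ the function
\[
\exp\Big(\lambda\varrho+\lambda^2(t+s^2)+2C\lambda\big(s-\sqrt{|t|}\big)\Big)
\]
is a positive supersolution of the heat equation. Evaluating it at $(z,t)$, we get
\[
\int_\M e^{\lambda d_s(z,\cdot)}H(z,t;\cdot,-s^2)\,d\!\Vol\leq e^{\lambda^2s^2+C'\lambda s}.
\]
Taking $\lambda=\rho/2s$ gives \eqref{eq tail}.

\medskip
\emph{Proof of \emph{(d)} and \emph{(e)}.} The gradient bound is preserved because $\Box|\nabla u|^2=-2|\nabla^2u|^2$. By \eqref{eq tail}, $|u(z,t)-u(z,-r^2)|\leq C\Gamma r$ for $t>-r^2$, which proves (d). If $K$ is large, a solution of the Lichnerowicz heat equation satisfies $\Box|h|\leq K|t|^{-1}|h|$ weakly. Thus $|t|^K|h|$ is a subsolution, and (e) follows from \eqref{eq tail}.

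\medskip
\emph{Proof of \emph{(a)}.} Let $t\geq-s^2/4$. On the time interval $[-s^2,-s^2/2]$ the geometry is uniformly bounded at scale $s$. So \eqref{eq tail} and the local mean value inequality give the Gaussian upper bound for $H(z,t;\cdot,-s^2)$. By \eqref{eq tail}, at time $-s^2/2$ half of the mass lies within distance $Cs$ of $z$, and the local Harnack inequality gives the lower bound.

Given $\phi\in C_c^\infty(\M)$, let $u$ solve the heat equation with $u(\cdot,-s^2)=\phi$. Then
\[
\int_\M\phi\,H(z,t;\cdot,-s^2)\,d\!\Vol=u(z,t)\to u_0(z)\quad\text{as }t\to0 .
\]
Hence $H(z,t;\cdot,\cdot)$ converges, smoothly on compact sets by interior estimates, to a solution $H_z$ with the stated bounds. It has unit mass by \eqref{eq tail}. If $H'$ is another solution of unit mass with a Gaussian bound centered at $z$, then $\int uH'\,d\!\Vol$ is constant in time and tends to $u_0(z)$. Since $\phi$ and $s$ are arbitrary, $H'=H_z$.

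\medskip
\emph{Proof of \emph{(b)} and \emph{(c)}.} For the kernel based at a point $(z,t)$ with $t<0$, let $W(\tau)$ be Perelman's entropy and $N(\tau)$ the Nash entropy at backward time $\tau$. On complete solutions with bounded curvature (\cite{Per}, \cite{CTY}, \cite{HN}) we have
\[
W\leq0,\qquad W'(\tau)=-2\tau\int|S|^2d\nu,\qquad N(\tau)=\frac1\tau\int_0^\tau W,
\]
where $S$ and $\nu$ are defined as in Lemma \ref{lem standard}, with $\tau$ in place of $|t|$. Hence $N$ is nonpositive and nonincreasing, and $2N(2\tau)-N(\tau)\leq W(\tau)\leq N(\tau)$. It follows that
\[
\int_{s^2}^{4s^2}\tau\int|S|^2d\nu\,d\tau=\tfrac12\big(W(s^2)-W(4s^2)\big)\leq N(s^2)-N(16s^2).
\]
Now let $t\to0$. The Gaussian bound and Bishop's volume comparison give uniform control of the tails of $H|\log H|$. So $N(s^2)\to\E_z(s)$, and Fatou's lemma gives the inequality in (b). The lower bound for $\E_z$ follows from $H_z(\cdot,-s^2)\leq Cs^{-n}$.

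Finally, in the situation of (c), every subsequential limit of $H_{z_i}$ has unit mass and a Gaussian bound centered at $z$, so it equals $H_z$. The same control of the tails shows that the entropies converge. \qed

\end{document}
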